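# Howe–Moy isomorphisms and wild ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pure minimal $K$-type of a general linear group over a local field $F$ comes with a field extension $E/F$. When $E/F$ is tame, Howe and Moy identified its Hecke algebra, compatibly with supports, with a matrix algebra over a Hecke algebra of $GL_d(E)$. We decide whether tameness can be dropped.

In characteristic $p$ it can: the isomorphism always exists, even when $E/F$ is inseparable. The proof constructs an analogue for Hecke algebras of Laumon's local Fourier transform, which turns a wild type into a tame type of a larger group over another field.

In characteristic zero it cannot. Over every finite extension $F$ of $\mathbb Q_p$, the isomorphism exists in depth less than $v_F(p)$, but fails for wild types once $d$, and then the depth, are large.

## 1. Introduction

Howe and Moy proposed to classify the representations of $GL_n$ over a local field by descent ([Ho], [HM1], [HM2]). One finds in a representation a character of a congruence subgroup, called a minimal $K$-type, and identifies the Hecke algebra of that character with a Hecke algebra of a smaller group. The essential case is that of *pure* minimal $K$-types, where the smaller group is the centralizer of a field.

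### 1.1. Pure minimal $K$-types

**1.1.1.** Let $F$ be a non-archimedean local field, with ring of integers $\mathfrak o$, uniformizer $\varpi_F$ and residue field $k$ of characteristic $p$. Fix a character $\psi$ of $F$ which is trivial on $\varpi_F\mathfrak o$ and induces a non-trivial character $\psi_0$ of $k$.

Let $E=F[\beta]$ be a finite extension with ramification index $b$ and uniformizer $\varpi$, and let $v_E(\beta)=-a<0$. We assume that $\beta$ is *minimal*: $a$ and $b$ are coprime, and the residue class of $\varpi_F^a\beta^b$ generates $k_E$ over $k$.

**1.1.2.** For $d\geq1$, put $V=E^d$, $G=GL_F(V)$ and $G_E=GL_d(E)$. Consider the lattice chain and the filtration
$$L_j=\bigoplus_{\alpha=0}^{d-1}\mathfrak p_E^{\lceil (j-\alpha)/d\rceil},\qquad \mathfrak a_m=\{y\in \operatorname{End}_F V: yL_j\subset L_{j+m}\text{ for all } j\}.$$
For $m\ge1$, let $U^m=1+\mathfrak a_m$ and $I^m=U^m\cap G_E$. Thus $I^1$ is a pro-$p$ Iwahori subgroup of $G_E$. Set $s=ad$ and $r=bd$.

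The *pure minimal $K$-type* attached to these data is the character
$$\psi_\beta(1+y)=\psi(\operatorname{tr}_F\beta y)$$
of $U^s$. Its depth is $a/b$. It is *wild* if $p\mid b$, and *tame* otherwise.

**1.1.3.** Let $\mathcal H(G)$ be the convolution $*$-algebra of locally constant, compactly supported complex measures on $G$. Let $e$ be the idempotent attached to $\psi_\beta$. We wish to compare
$$H=e\,\mathcal H(G)\,e\qquad\text{and}\qquad H^E=\mathcal H(I^s\backslash G_E/I^s).$$

Embed $k_E^\times$ in $E^\times$ by Teichmüller representatives, and let $\mathcal W$ be the group of monomial matrices with non-zero entries in $k_E^\times\varpi^{\mathbb Z}$. As recalled in Sect. 2.1,
$$H=\bigoplus_{n\in\mathcal W}H_n,\qquad H^E=\bigoplus_{n\in\mathcal W}H^E_n,$$
where the summands consist of the elements supported on $U^1nU^1$ and on $I^1nI^1$, respectively.

A *Howe–Moy isomorphism* is an isomorphism of algebras $H\simeq M_l(H^E)$, for some $l$, which carries $H_n$ onto $M_l(H^E_n)$ for every $n$.

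### 1.2. The problem of wild types

Howe and Moy [HM2] constructed such isomorphisms for tame types. Their construction uses the orthogonal decomposition of $\operatorname{End}_FV$ into $\operatorname{End}_EV$ and a complement, compatibly with the filtration. No such decomposition exists when $p\mid b$, and the wild case was left open.

The admissible dual of $GL_n$ was later classified for all $p$ by Bushnell and Kutzko [BK]. They use refined types, and their Hecke algebra isomorphisms concern one Bernstein component at a time. The algebra $H$ involves all the components which contain $\psi_\beta$, together with their restrictions to $U^1$. The isomorphisms since obtained for other groups, most recently in [AFMO], assume tameness.

For wild types, the case $d=1$ is covered by Carayol's construction [Ca], and for $a=1$ the character $\psi_\beta$ is essentially a simple character in the sense of [BK]. We know of no earlier result on the problem outside these two cases.

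### 1.3. Overview of the results

The answer depends on the characteristic of $F$.

**Theorem 1.3.1.** *If $a/b<v_F(p)$, then a Howe–Moy isomorphism exists for every $d$, and it can be chosen to respect the involutions. In particular, if $F$ has characteristic $p$, every pure minimal $K$-type admits one.*

**Theorem 1.3.2.** *Let $F$ be a finite extension of $\mathbb Q_p$, and fix the degree $[E:F]$. For every sufficiently large $d$ there is a number $a(d)$ such that no wild pure minimal $K$-type with $a\geq a(d)$ admits a Howe–Moy isomorphism.*

For a given $p$-adic field, we do not determine the exact set of pairs $(d,a)$ for which the isomorphism exists.

**1.3.3.** Here is the strategy for Theorem 1.3.1 when $F=k((t))$. The field $E$ contains a second local field,
$$F'=k((z)),\qquad z=t/\beta,$$
over which it has ramification index $a+b$. If $p$ divides $b$, it does not divide $a+b$. It therefore suffices to compare $H$ with the Hecke algebra of the tame type that $\beta$ defines in $GL_{F'}(V)$.

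The two groups are linked by the finite modules $L_i/zL_i$. Over $F$, such a module is a quotient of a lattice. Over $F'$, the operator $t$ on it is a character of a first congruence subgroup. This identifies the parts of the two Hecke algebras supported on a parahoric subgroup. We then show that these identifications glue as $i$ varies.

**1.3.4.** For Theorem 1.3.2, observe that a wild type does not determine $E$: fields with different discriminants give the same character $\psi_\beta$. We show that, for large $d$ and $a$, the supports in $H$ determine any prescribed truncation of $\mathfrak o_E$. In characteristic zero this is a contradiction. In characteristic $p$, all the fields in question are abstractly isomorphic.

**1.3.5.** Several of the ideas come from elsewhere. The change of rank and of variable in 1.3.3 is that of Laumon's local Fourier transform of Galois representations [La], which Henniart [He] used to remove powers of $p$ from the dimension. The two readings of a finite module resemble Harnad's duality [Ha] and the level structures of [AKY].

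In Lemma 3.2.3 we expand along an abelian normal subgroup and use a transitive action on a coset of its characters. This technique comes from the theory of Whittaker models; see [Ro], and [Be, Sects. 6–7] for its categorical form. Our gluing lemma is a version of Howe's presentation of Hecke algebras [Ho], and the last step in characteristic zero is von Staudt's construction of ring operations.

### 1.4. Conventions and contents

Representations are smooth and complex. If $f$ is the idempotent attached to a character $\chi$ of a compact open subgroup, then $uf=fu=\chi(u)f$ for $u$ in that subgroup. An isomorphism is *graded* if it respects the decompositions indexed by $\mathcal W$.

Sect. 2 describes $H$ in terms of parahoric subalgebras and recalls the tame case. Sect. 3 constructs the Fourier transform and proves Theorem 1.3.1. Sect. 4, which is independent of Sect. 3, proves Theorem 1.3.2.

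## 2. Hecke algebras of minimal $K$-types

In this section $F$ is arbitrary. We explain how to define a homomorphism out of $H$, and we record the known results that we need.

### 2.1. The grading

**2.1.1.** The elements of $G$ that intertwine $\psi_\beta$ form the set $U^1G_EU^1$, and $U^1gU^1\cap G_E=I^1gI^1$ for $g\in G_E$ ([BK, (1.5.8), (1.6.1)]). Since $\mathcal W$ represents $I^1\backslash G_E/I^1$, this gives the decomposition of 1.1.3.

The idempotent $e$ is central in $\mathcal H(U^1)$. Hence $H_1$ is a finite-dimensional $C^*$-algebra, and $H_n=H_1nH_1$.

**Lemma 2.1.2.** *If there is a graded $*$-isomorphism $M_{l}(H)\simeq M_{l'}(H^E)$, then there is a Howe–Moy isomorphism respecting the involutions.*

*Proof.* The algebra $H_1^E=\mathbb C[I^1/I^s]$ has a one-dimensional module, so $l$ divides $l'$. The first diagonal matrix unit of $M_l(H_1)$ has relative rank $1/l$ in each simple module. Its image is therefore unitarily conjugate in $M_{l'}(H^E_1)$ to the sum of the first $l'/l$ diagonal matrix units. Pass to the corresponding corners. ∎

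### 2.2. Gluing parahoric subalgebras

**2.2.1.** Write $\mathcal W=\mathsf T\rtimes(W_{\rm aff}\rtimes\Pi^{\mathbb Z})$, where $\mathsf T=(k_E^\times)^d$ and $\Pi L_j=L_{j+1}$. For $d\geq2$, the Coxeter group $W_{\rm aff}$ has simple reflections $\sigma_m$, $m\in\mathbb Z/d$, where $\sigma_m$ moves only the $L_j$ with $j\equiv m$. For $d=1$ it is trivial. Extend its length function $\ell$ to $\mathcal W$, giving length zero to $\mathsf T$ and $\Pi$. Elements of length zero commute with $e$.

Let $K_i\subset G$ be the stabilizer of all the lattices $L_j$ with $j\equiv i \pmod d$. For a subgroup $K\supset U^1$, let $H(K)$ be the subalgebra of $H$ supported on $K$.

**Lemma 2.2.2.** *If $\ell(nn')=\ell(n)+\ell(n')$, multiplication gives a bijection $H_n\otimes_{H_1}H_{n'}\to H_{nn'}$.*

*Proof.* Let $m=1$ or $m=s$. Decompose $n^{-1}\mathfrak a_mn$, $\mathfrak a_m$ and $n'\mathfrak a_mn'^{-1}$ into $d^2$ blocks. Each block is a member of the valuation filtration of $\operatorname{End}_FE$. The diagonal blocks are the same for all three lattices. An off-diagonal block depends monotonically on the position of the alcove among the walls belonging to the corresponding root of $G_E$.

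As the lengths add, the middle alcove lies on a minimal gallery between the other two. So each block of $\mathfrak a_m$ lies between the corresponding blocks of the other two lattices. Comparing indices, we obtain
$$U^m=(U^m\cap n^{-1}U^mn)(U^m\cap n'U^mn'^{-1}),\qquad n^{-1}U^mn\cap n'U^mn'^{-1}\subset U^m.$$

For $m=s$, the first equality gives $enen'e=enn'e$, because $n$ and $n'$ commute with $\beta$. For $m=1$, the two relations say that
$$U^1nU^1\times^{U^1}U^1n'U^1\longrightarrow U^1nn'U^1$$
is bijective. Thus $\mathcal H(U^1nU^1)\otimes_{\mathcal H(U^1)}\mathcal H(U^1n'U^1)\simeq\mathcal H(U^1nn'U^1)$. Our map is the restriction of this isomorphism to a direct summand, so it is injective. Its image is $H_1nn'H_1$. ∎

**Proposition 2.2.3.** *Let $S$ be a unital $*$-algebra and $\Pi_S\in S$ a unitary. Let $\varphi_i:H(K_i)\to S$, $i\in\mathbb Z$, be unital $*$-homomorphisms such that*

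(a) *$\varphi_i=\varphi_j$ on $H(K_i\cap K_j)$ whenever $0<j-i\leq\min(2,d)$;*

(b) *$\varphi_{i+1}(\Pi h\Pi^{-1})=\Pi_S\varphi_i(h)\Pi_S^{-1}$.*

*Then the $\varphi_i$ extend to a $*$-homomorphism $\varphi:H\to S$ with $\varphi(\Pi e)=\Pi_S$.*

*Proof.* For $w\in W_{\rm aff}$ put $R_w=\bigoplus_{c\in\mathsf T}H_{cw}$. Then $R_1=H_1\rtimes\mathsf T$, and Lemma 2.2.2 gives $R_w\otimes_{R_1}R_{w'}\simeq R_{ww'}$ when the lengths add.

By (a), all the $\varphi_i$ agree on $R_1$. Those with $i\not\equiv m$ agree on $R_{\sigma_m}$, since consecutive such indices differ by $1$ or $2$. Each reduced expression of $w$ now defines a map $R_w\to S$. Every braid relation takes place inside some $K_i$, so by Matsumoto's theorem this map does not depend on the expression.

Multiplicativity on $R_{\sigma_m}\times R_w$ is clear if $\ell(\sigma_mw)>\ell(w)$. Otherwise, write $R_w=R_{\sigma_m}R_{\sigma_mw}$ and use that $R_1\oplus R_{\sigma_m}$ is a subalgebra of some $H(K_i)$. Finally, $H=(\bigoplus_wR_w)\rtimes\Pi^{\mathbb Z}$, and (b) extends the homomorphism to $H$. It respects the involutions on a set of generators. ∎

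### 2.3. Tame types and close fields

We need the result of [HM2] only in characteristic zero. In our notation it reads as follows.

**Theorem 2.3.1** (Howe–Moy). *Suppose that $F$ has characteristic zero and $p\nmid b$. There are a group $U^s\subset J\subset U^1$ with $J\cap G_E=I^s$ and an irreducible representation $\eta$ of $J$, both normalized by $I^1$, with the following properties.*

(a) *An irreducible representation of $U^1$ contains $\eta$ if and only if it contains $\psi_\beta$.*

(b) *There is a $*$-isomorphism from the Hecke algebra of $(I^s,\psi_\beta)$ in $G_E$ to that of $(J,\eta)$ in $G$, taking functions supported on $I^sgI^s$ to functions supported on $JgJ$.*

**2.3.2.** This gives a Howe–Moy isomorphism in the sense of 1.1.3, respecting the involutions. Indeed, by (b), the intertwining of $\eta$ in $U^1$ is $I^1J$. So every representation $\tau$ as in (a) is induced from its $\eta$-isotypic part, and
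$$\dim\tau=[U^1:I^1J]\cdot\dim\eta\cdot\dim\operatorname{Hom}_J(\eta,\tau).$$
Hence $\operatorname{Ind}_{U^s}^{U^1}\psi_\beta$ is a multiple of $\operatorname{Ind}_J^{U^1}\eta$. Induce compactly to $G$ and take endomorphism algebras. Finally, $\psi_\beta|_{I^s}$ extends to a unitary character $\omega\circ\det$ of $G_E$, and twisting identifies its Hecke algebra with $H^E$.

**2.3.3.** We also use the following form of Kazhdan's isomorphism, due to Howe and Lemaire ([Ho], [Le]; see also [Ga, Theorem 3.13]). Let $\mathfrak I$ be the standard Iwahori order of $M_n(F)$, and $I_m=1+\varpi_F^m\mathfrak I$. Suppose given a second local field $\tilde F$ and an isomorphism $\mathfrak o/\varpi_F^m\simeq\tilde{\mathfrak o}/\varpi_{\tilde F}^m$ matching the uniformizers. It identifies $\mathfrak I^\times/I_m$ with its analogue over $\tilde F$. Then matching the probability measures on the double cosets $I_mxwyI_m$ gives an isomorphism of the $I_m$-biinvariant Hecke algebras. Here $x,y\in\mathfrak I^\times/I_m$, and $w$ runs over the monomial matrices with entries in $\varpi_F^{\mathbb Z}$.

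Write $\varpi^b\equiv\zeta\varpi_F$ and $\beta\equiv\kappa\varpi^{-a}$ modulo $1+\mathfrak p_E$, with $\zeta,\kappa\in k_E^\times$. Call $(k_E/k,\psi_0,a,b,d,\zeta,\kappa)$ the *symbol* of the type. Each symbol occurs over every local field with residue field $k$: adjoin a $b$-th root of $\zeta\varpi_F$ to the unramified extension with residue field $k_E$.

**Lemma 2.3.4.** *Among types with $a/b<v_F(p)$, the graded $*$-algebras $H$ and $H^E$ depend only on the symbol.*

*Proof.* Put $m=\lfloor a/b\rfloor+1$. The hypothesis gives
$$\mathfrak o/\varpi_F^m\simeq k[t]/t^m,\qquad \mathfrak o_E/\varpi^a\simeq k_E[x]/x^a,$$
with $\varpi_F\mapsto t$ and $\varpi\mapsto x$. The assertion for $H^E$ follows at once from 2.3.3.

For $H$, use the $F$-basis $c\varpi^j$ of $E$, where $0\le j<b$ and $c$ runs over a $k$-basis of $k_E$. In the resulting basis of $V$, suitably ordered, $(L_j)$ is a standard chain and $I_m\subset U^{s+1}$. The character $\psi_\beta$ depends only on the action of $\beta$ on $\bigoplus_jL_j/L_{j+1}$, which the symbol determines.

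Apply the Bruhat decomposition over $k$ to the maps induced by $n\in\mathcal W$ on the graded pieces of each copy of $E$. This writes $n\in U^1xwy$ as in 2.3.3, where $w$ is determined by the symbol, and the entries of $x$ and $y$ are Teichmüller representatives of elements determined by the symbol. So 2.3.3 matches the idempotents $e$ and the spaces $H_n$. ∎

**Corollary 2.3.5.** *Tame types in characteristic $p$ admit Howe–Moy isomorphisms respecting the involutions.*

*Proof.* Realize the symbol over a sufficiently ramified extension of $\mathbb Q_p$, and apply 2.3.2. ∎

## 3. The local Fourier transform of Hecke algebras

In this section $F=k((t))$. After multiplying $\beta$ by a unit of $F$, we may assume that $\psi(\sum c_jt^j)=\psi_0(c_0)$.

### 3.1. Statement of the theorem

**3.1.1.** Put $z=t/\beta$, $\mathfrak o'=k[[z]]$ and $F'=k((z))\subset E$. Then
$$tL_j=L_{j+r},\qquad zL_j=L_{j+r+s}.$$
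We have $E=F'[\beta]$, with ramification index $a+b$. Moreover $z^a\beta^{a+b}=t^a\beta^b$, so $\beta$ is minimal over $F'$.

Give $F'$ the character $\sum c_jz^j\mapsto\psi_0(c_0)$. The same $V$, chain $(L_j)$ and element $\beta$ define a type in $G'=GL_{F'}(V)$. We mark the associated objects with a prime. The group $\mathcal W$ is common to both sides.

**Theorem 3.1.2.** *There is a graded $*$-isomorphism $H'\simeq M_l(H)$ for some $l$.*

Write $\operatorname{res}(y)$ for the constant coefficient of the trace of an $F$-linear operator $y$. If $y$ preserves an $\mathfrak o$-lattice $L$, this is the $k$-trace of $y$ on $L/tL$. Define $\operatorname{res}'$ in the same way over $F'$.

### 3.2. The transform at one lattice

**3.2.1.** Let $W_i=L_i/zL_i$, filtered by the images of the $L_j$. A $k$-linear endomorphism of $W_i$ has *order $\geq m$* if it shifts this filtration by at least $m$.

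Choose vectors $v_\alpha\in L_{j_\alpha}$ lifting bases of the spaces $L_j/L_{j+1}$ for $i\le j<i+r$. They form an $\mathfrak o$-basis of $L_i$. The $t^nv_\alpha$ with $n\ge0$ and $j_\alpha+nr<i+r+s$ form a $k$-basis of $W_i$ adapted to the filtration. Lifting the images of the $v_\alpha$ gives two facts.

* Every endomorphism of $W_i$ of order $\geq s$ is induced by an element of $\mathfrak a_s$. It commutes with $t$ automatically, since both products have order $\geq r+s$ and so vanish.
* Every automorphism of $W_i$ that commutes with $t$ and preserves the images of the $L_j$ with $j\equiv i\pmod d$ is induced by an element of $K_i$.

The kernel of $K_i\to GL_k(W_i)$ lies in $U^{s+1}$, because $zL_i\subset L_{j+s+1}$ for $i\le j<i+r$.

**3.2.2.** On the other side, consider the normal subgroup $N_i=1+z\operatorname{End}_{\mathfrak o'}(L_i)$ of $U'^1$ and its character
$$\chi_i(1+zX)=\psi_0(\operatorname{res}'(\beta zX))=\psi_0(\operatorname{tr}(tX\mid W_i)).$$
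Let $f_i$ be the associated idempotent. It commutes with $e'$. The $\chi_i$ and $\psi'_\beta$ are all given by the formula $u\mapsto\psi_0(\operatorname{res}'\beta(u-1))$, so they agree on intersections.

A $k$-linear section $W_i\to L_i$ identifies $L_i$ with $W_i\otimes_k\mathfrak o'$. For $u\in\operatorname{End}_kW_i$, write $\tilde u=u\otimes1$. If $u$ has order $\geq m$, then $\tilde u\in\mathfrak a'_m$.

For $g\in K_i$, let $\tilde g$ be this lift of the automorphism that $g$ induces on $W_i$. That automorphism commutes with $t$, so $\tilde g$ commutes with $f_i$. Put
$$\rho_i(g)=\tilde gf_i .$$
Changing the section conjugates $\tilde g$ by an element of $N_i$, so $\rho_i$ does not depend on the section. It integrates to a $*$-homomorphism $\mathcal H(K_i)\to f_i\mathcal H(G')f_i$.

**Lemma 3.2.3.** *The idempotent $e'$ is a sum of mutually orthogonal $U'^1$-conjugates of $e'f_i$.*

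*Proof.* The group $1+z^2\operatorname{End}(L_i)$ lies in $U'^{s+1}$. The quotient of $N_i$ by it is $\operatorname{End}_kW_i$, whose characters are $X\mapsto\psi_0(\operatorname{tr}TX)$. The image of $N_i\cap U'^s$ consists of the endomorphisms of order $\geq-r$. So the characters occurring in $e'$ are those for which $T-t$ has order $\geq r+1$.

For such $T$, define $g(t^nv_\alpha)=T^nv_\alpha$ on the basis of 3.2.1. Then $g-1$ has order $\geq1$ and $gt=Tg$. Thus $\tilde g\in U'^1$ conjugates $\chi_i$ to the character given by $T$. ∎

**Proposition 3.2.4.** *We have $\rho_i(e)=e'f_i$. For $n\in\mathcal W\cap K_i$, the map $\rho_i$ is a bijection from $H_n$ onto $f_iH'_nf_i$.*

*Proof.* Let $y\in\mathfrak a_s$ induce $u$ on $W_i$. Then $\operatorname{res}(\beta y)$ is the sum of the traces of $\beta y$ on $L_j/L_{j+1}$ for $i\le j<i+r$. Likewise, $\operatorname{res}'(\beta\tilde u)$ is the sum of the traces of $\beta\tilde u$ for $i\le j<i+r+s$. The first $r$ terms agree. The others vanish, since for $j\geq i+r$ we have $\tilde uL_j\subset L_{i+r+2s}$. Hence
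$$\psi_\beta(1+y)=\psi'_\beta(1+\tilde u).$$
By 3.2.1, the elements $1+\tilde u$ so obtained form a complement to $U'^s\cap N_i$ in $U'^s$. This proves $\rho_i(e)=e'f_i$.

The algebra $H(K_i)$ embeds in the group algebra of the image of $K_i$ in $GL_k(W_i)$, and distinct elements of that image give disjoint cosets $\tilde gN_i$. So $\rho_i$ is injective on $H(K_i)$. Since $\tilde n^{-1}n\in N_i$, the element $\rho_i(n)$ is a multiple of $nf_i$. Therefore $\rho_i(H_n)\subset f_iH_n'f_i$.

Conversely, let $\gamma\in U'^1nU'^1$. It normalizes $N_i$, and $f_i\gamma f_i=0$ unless it commutes with $t$ on $W_i$. In that case, by 3.2.1, it acts on $W_i$ as some $g\in K_i$, and $e'f_i\gamma f_ie'$ is a multiple of $\rho_i(ege)$. So the image of $H(K_i)$ is the whole direct sum of the $f_iH'_nf_i$. ∎

### 3.3. Changing the lattice

**3.3.1.** Let $0<j-i\leq d$. Choose a $k$-complement $Y$ to $L_j$ in $L_i$. Since $d\le r$ and $d\le s$, we have $tY\subset L_j$ and $tY\cap zL_i=0$. So we can choose a complement $Z$ to $zL_i$ in $L_j$ that contains $tY$. Then
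$$L_i=(Y\oplus Z)\otimes\mathfrak o',\qquad L_j=(Z\oplus zY)\otimes\mathfrak o'.$$
We use these sections to compute $\rho_i$ and $\rho_j$, and we write elements of $G'$ in blocks with respect to $(Y,Z)$. For $\theta\in GL_k(Y)$, let $\tilde\theta=\operatorname{diag}(\theta,1)$. Define
$$\Phi=\sum_{\theta\in GL_k(Y)}f_j\,\tilde\theta\,f_i .$$

**Proposition 3.3.2.** *For $g\in K_i\cap K_j$, we have $\rho_j(g)\Phi=\Phi\rho_i(g)$.*

*Proof.* Both $t$ and $g$ act on $L_i/zL_j=Y\oplus Z\oplus zY$. Identifying $zY$ with $Y$, write their matrices as
$$t=\begin{pmatrix}0&0&0\\ \xi&T&0\\0&\xi'&0\end{pmatrix},\qquad g=\begin{pmatrix}g_1&0&0\\ \gamma&g_2&0\\ *&\gamma'&g_3\end{pmatrix}.$$
The first column of the equation $gt=tg$ reads
$$g_2\xi=\xi g_1+T\gamma,\qquad \gamma'\xi=\xi'\gamma.\tag{3.1}$$
The lifts of $g$ that define $\rho_i$ and $\rho_j$ are
$$g^{(i)}=\begin{pmatrix}g_1&0\\ \gamma&g_2\end{pmatrix},\qquad g^{(j)}=\begin{pmatrix}g_3&z\gamma'\\0&g_2\end{pmatrix}.$$

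Put $\vartheta=g_3\theta g_1^{-1}$, $\mu=\gamma'g_2^{-1}$ and $\nu=-\gamma g_1^{-1}$. Then
$$g^{(j)}\,\tilde\theta\,(g^{(i)})^{-1}=\begin{pmatrix}\vartheta+z\mu\nu&z\mu\\ \nu&1\end{pmatrix}=n_j\,\tilde\vartheta\,n_i,$$
where
$$n_j=\begin{pmatrix}1&0\\ \nu\vartheta^{-1}&1\end{pmatrix}\in N_j,\qquad n_i=1+z\begin{pmatrix}\vartheta^{-1}\mu\nu&\vartheta^{-1}\mu\\-\nu\vartheta^{-1}\mu\nu&-\nu\vartheta^{-1}\mu\end{pmatrix}\in N_i .$$
By the definition of the characters,
$$\chi_j(n_j)\chi_i(n_i)=\psi_0\Big(\operatorname{tr}\vartheta^{-1}\big(\xi'\nu+\mu(\xi-T\nu)\big)\Big).$$

The first relation in (3.1) gives $\xi-T\nu=g_2\xi g_1^{-1}$. So the inner bracket equals $(\gamma'\xi-\xi'\gamma)g_1^{-1}$, which is zero by the second relation. Thus
$$\rho_j(g)\,f_j\tilde\theta f_i\,\rho_i(g^{-1})=f_j\tilde\vartheta f_i .$$
Now sum over $\theta$. ∎

**Lemma 3.3.3.** *If $j=i+1$, then $e'\Phi e'=e'f_{i+1}f_i$. If $j=i+2$, then $e'\Phi e'$ is a positive multiple of $e'f_{i+2}f_{i+1}f_i$.*

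*Proof.* Suppose that $e'\tilde\theta e'\neq0$, so that $\tilde\theta\in U'^1nU'^1$ with $n\in\mathcal W$. The element $\tilde\theta$ fixes $L_j,\dots,L_{i+r+s}$ and acts trivially on their successive quotients. The same then holds for $n$. There are at least $d$ such quotients, so $n=1$. Hence only the $\theta$ with $\tilde\theta\in U'^1$ contribute. For $j=i+1$, this leaves $\theta=1$.

For $j=i+2$, write $Y=Y_1\oplus Y_2$ with $Y_2\subset L_{i+1}$. The remaining $\tilde\theta$ form the group $1+\operatorname{Hom}_k(Y_1,Y_2)$. Reduction modulo $z$ shows that
$$N_{i+1}=\big(1+\operatorname{Hom}_k(Y_1,Z)\big)\cdot\big(1+\operatorname{Hom}_k(Y_1,Y_2)\big)\cdot(N_{i+1}\cap N_i).$$
The first factor lies in $N_{i+2}$. The character $\chi_{i+1}$ is trivial on the second, because $tY_2\subset Z$. Expanding $f_{i+1}$ along this product gives the claim. ∎

**Proposition 3.3.4.** *A positive multiple $u_i$ of $e'f_{i+1}f_i$ satisfies $u_i^*u_i=e'f_i$ and $u_iu_i^*=e'f_{i+1}$. If $0<j-i\le\min(2,d)$ and $h\in H(K_i\cap K_j)$, then*
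$$u_{j-1}\cdots u_i\,\rho_i(h)=\rho_j(h)\,u_{j-1}\cdots u_i .$$

*Proof.* The second assertion follows from Propositions 3.2.4 and 3.3.2 and Lemma 3.3.3.

For the first, take $j=i+1$ in 3.3.1, so that
$$N_{i+1}=(1+\operatorname{Hom}_k(Y,Z))\cdot(N_{i+1}\cap N_i).$$
For $\nu:Y\to Z$, we have $f_i(1+\tilde\nu)f_i=0$ unless $\nu$ commutes with $t$ on $W_i$. Since $\nu t=0$, this condition means $t\nu=0$, that is, $\nu(Y)\subset L_{i+s}$. Then $1+\tilde\nu\in U'^s$, and it acts on $e'$ through $\chi_{i+1}$. So $e'f_if_{i+1}f_i$ is a positive multiple of $e'f_i$, and we can normalize $u_i$ so that $u_i^*u_i=e'f_i$.

Now $u_iu_i^*$ is a subprojection of $e'f_{i+1}$. In the regular representation of $H'_1$, both have the same trace as $e'f_i$, since $e'f_{i+1}=\Pi e'f_i\Pi^{-1}$. So they are equal. ∎

### 3.4. Proof of the first main theorem

*Proof of Theorem 3.1.2.* Put $f=e'f_0$ and $S=fH'f$, graded by $S_n=fH'_nf$. Lemma 3.2.3 supplies matrix units in $H'_1$, and hence a graded $*$-isomorphism $H'\simeq M_l(S)$. In particular, Lemma 2.2.2 holds for $S$.

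Define partial isometries $w_i\in H'_1$ from $f$ to $e'f_i$, for all $i\in\mathbb Z$, by $w_0=f$ and $w_{i+1}=u_iw_i$. Set
$$\varphi_i(h)=w_i^*\rho_i(h)w_i,\qquad \Pi_S=u_0^*\,\Pi f .$$
Condition (a) of Proposition 2.2.3 follows from Proposition 3.3.4. Since $\Pi$ commutes with $t$ and $z$, conjugation by $\Pi$ carries $\rho_i$ to $\rho_{i+1}$ and $u_i$ to $u_{i+1}$. Hence $\Pi w_i\Pi^{-1}=w_{i+1}u_0^*$, which gives (b).

We obtain a $*$-homomorphism $\varphi:H\to S$. By Proposition 3.2.4, it maps $H_n$ bijectively to $S_n$ when $n$ is a power of $\Pi$ times an element of some $K_i$. This covers all $n$ of length at most one. Lemma 2.2.2 extends the conclusion to every $n$. ∎

*Proof of Theorem 1.3.1.* By Lemma 2.3.4, we may assume that $F=k((t))$. If $p\nmid b$, apply Corollary 2.3.5. If $p\mid b$, then $p\nmid a+b$, so that corollary applies over $F'$. We get graded $*$-isomorphisms
$$M_l(H)\simeq H'\simeq M_{l'}(H^E),$$
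and Lemma 2.1.2 concludes the proof. ∎

**Corollary 3.4.1.** *Let $F$ be any local field with $a/b<v_F(p)$. The irreducible representations of $G$ containing $\psi_\beta$ are in bijection with the irreducible representations of $G_E$ having $I^s$-fixed vectors. The bijection preserves supercuspidality, and the multiplicity of $\psi_\beta$ is a constant times the dimension of the $I^s$-invariants.*

*Proof.* The two sets parametrize the simple modules of $H$ and of $H^E$. Harish-Chandra's criterion on matrix coefficients says that a representation is supercuspidal exactly when the graded pieces act by zero on its module for all $n$ outside finitely many cosets of $\varpi^{\mathbb Z}$. ∎

## 4. Wild types in characteristic zero

We now show that a Howe–Moy isomorphism constrains the ring of integers of its target field. From here on, primes refer to that target.

### 4.1. Statement of the rigidity theorem

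**4.1.1.** For $\gamma\in U^1G_EU^1$, define the *Cartan type* $c(\gamma)$ to be the multiset of valuations of the elementary divisors of any element of $G_E\cap U^1\gamma U^1$. It can be read off from the indices $[L_{jd}:L_{jd}\cap\gamma L_0]$, $j\in\mathbb Z$. For $\lambda\in\mathbb Z^d$, put $\varpi^\lambda=\operatorname{diag}(\varpi^{\lambda_1},\dots,\varpi^{\lambda_d})$.

Fix $d$ and a minimal element $\beta_0$ with $E=F[\beta_0]$. We consider the types given by $\beta=\varpi_F^{-n}\beta_0$, $n\geq0$. Fix also a local field $E'$ with uniformizer $\varpi'$ and with the same residue cardinality $Q$ as $E$. Let $H'$ be the Hecke algebra of $GL_d(E')$ at level $I'^s$, where $s=ad$ as before.

**Theorem 4.1.2.** *Let $m\geq1$ and $d\geq Q^{2m}+3$. Suppose that, for infinitely many $n$, there is an algebra isomorphism $\varphi:H\to M_l(H')$, with $l$ depending on $n$, such that*

(a) *$\varphi(H_{\varpi^\lambda})=M_l(H'_{\varpi'^\lambda})$ for all $\lambda\in\mathbb Z^d$;*

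(b) *for each Cartan type, $\varphi$ matches the elements supported on that type.*

*Then $\mathfrak o_E/\mathfrak p_E^m\simeq\mathfrak o_{E'}/\mathfrak p_{E'}^m$.*

For $E=F$, this is a partial converse to Kazhdan's theorem on close fields [Kaz]. A converse of a different kind, for $L^1$-isomorphisms of full Hecke algebras, is due to Karemaker [Kar].

Twisting as in 2.3.2, we regard $H'$ as the Hecke algebra of the type over $E'$ given by the scalar $\varpi'^{-a}$. The next subsection then applies to both sides.

### 4.2. Split representations of $U^1$

**4.2.1.** Let $M=GL_F(E)^d$, and let $N^\pm$ be the block upper and lower unipotent subgroups of $G$. Put $M^1=M\cap U^1$ and $T^1=(1+\mathfrak p_E)^d$. Let $\mathcal X$ be the set of irreducible representations of $M^1$ that contain $\psi_\beta|_{M\cap U^s}$.

We use the known case $d=1$ ([Ca]; see also [BK, Sect. 5.1]) in the following form: *all members of $\mathcal X$ have the same dimension, and each is stable under conjugation by $(E^\times)^d$.*

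**4.2.2.** Let $K=(K\cap N^-)M^1(K\cap N^+)$ be a compact open subgroup. For irreducible representations $\chi_1,\chi_2$ of $M^1$, Mackey's formula involves a single double coset and gives
$$\operatorname{Hom}_K\big(\operatorname{Ind}_{M^1(K\cap N^+)}^K\chi_1,\ \operatorname{Ind}_{M^1(K\cap N^-)}^K\chi_2\big)=\operatorname{Hom}_{M^1}(\chi_1,\chi_2).$$
Hence the irreducible representations of $K$ with fixed vectors under $K\cap N^+$ and under $K\cap N^-$ are parametrized by the irreducible representations $\chi$ of $M^1$. The representation $\tau_\chi(K)$ attached to $\chi$ has both fixed spaces isomorphic to $\chi$.

Let $\varepsilon_K$ be the product of the average over $K\cap N^-$, the central idempotent of $\chi$, and the average over $K\cap N^+$. It is non-zero, and it vanishes on every irreducible representation other than $\tau_\chi(K)$. So it is non-zero on $\tau_\chi(K)$. This has two consequences.

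* Orthogonal projection is an $M^1$-isomorphism between the two fixed spaces of $\tau_\chi(K)$.
* If $K^\circ\subset K$ is a subgroup of the same form, then $\tau_\chi(K)$ contains $\tau_\chi(K^\circ)$, since $\varepsilon_K$ has $\varepsilon_{K^\circ}$ as a middle factor.

We write $\tau_\chi$ for $\tau_\chi(U^1)$. It contains $\psi_\beta$ exactly when $\chi\in\mathcal X$, because $\psi_\beta$ is trivial on $U^s\cap N^\pm$.

**Lemma 4.2.3.** *A simple $H_1$-module is intertwined by every $\varpi^\lambda$ if and only if it is $\tau_\chi$ for some $\chi\in\mathcal X$.*

*Proof.* Since $\varpi^\lambda$ fixes $\chi$, both $\tau_\chi$ and its $\varpi^\lambda$-conjugate contain $\tau_\chi(U^1\cap\varpi^\lambda U^1\varpi^{-\lambda})$.

Conversely, choose $\lambda$ with $U^1\cap N^+\subset\varpi^\lambda U^{s+1}\varpi^{-\lambda}$. If $\varpi^\lambda$ intertwines $\tau$, then $\tau$ has a vector fixed by $U^1\cap N^+$. The same argument applies to $N^-$. ∎

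If $p_\tau$ is the central idempotent of $\tau$, the condition of the lemma says that $p_\tau H_{\varpi^\lambda}p_\tau\neq0$ for all $\lambda$. So an isomorphism satisfying (a) induces a bijection $\chi\mapsto\chi'$ from $\mathcal X$ to $\mathcal X'$.

**4.2.4.** Let $\mathfrak X=\beta_0M^1$, with additive Haar measure of total mass one. This set does not depend on $n$. Put $U^\flat=U^{d(\lfloor a/2\rfloor+1)}$. Each $X\in\mathfrak X$ defines a character
$$\psi_X(1+y)=\psi(\operatorname{tr}\varpi_F^{-n}Xy)$$
of $U^\flat$, which extends $\psi_\beta$ and is trivial on $U^\flat\cap N^\pm$.

**Lemma 4.2.5.** *Let $D\subset\mathfrak X$ be compact and open. The proportion of $\chi\in\mathcal X$ such that $\tau_\chi$ contains $\psi_X$ for some $X\in D$ is at least $\operatorname{vol}(D)$.*

*Proof.* In $\operatorname{Ind}_{M\cap U^s}^{M^1}\psi_\beta$, all the extensions of $\psi_\beta$ to $M\cap U^\flat$ occur equally often. They are the restrictions of the $\psi_X$, and each arises from a set of $X$ of the same volume. The members of $\mathcal X$ have equal dimension. So a proportion at least $\operatorname{vol}(D)$ of them contain $\psi_X|_{M\cap U^\flat}$ for some $X\in D$.

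For such $\chi$, take an eigenvector $v^+$ for this character in the $(U^1\cap N^+)$-fixed space of $\tau_\chi$. Let $v^-$ be its orthogonal projection to the other fixed space. As $\langle v^+,v^-\rangle\ne0$, some character of the abelian group $U^\flat/U^{s+1}$ occurs in both vectors. This character is trivial on $U^\flat\cap N^\pm$ and agrees with $\psi_X$ on $M\cap U^\flat$. So it is $\psi_X$. ∎

### 4.3. Transport of Cartan types

**Proposition 4.3.1.** *Under the hypotheses of Theorem 4.1.2, let $g\in G_E$ and let $\Sigma\subset\mathbb Z^d$ be a finite set containing $0$. There is $g'\in GL_d(E')$ such that*
$$c(g'\varpi'^\lambda)=c(g\varpi^\lambda)\quad\text{for all }\lambda\in\Sigma.$$

*Proof.* Choose an open normal subgroup $\Omega$ of $U^1$ such that $\gamma\Omega\gamma^{-1}\subset U^1$ for every $\gamma$ in the compact set of elements of type $c(g)$. Put $O_\lambda=\Omega T^1\varpi^\lambda$. For such $\gamma$,
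$$\gamma O_\lambda\subset U^1\gamma\varpi^\lambda U^1.\tag{4.1}$$
Define $O'_\lambda$ in the same way on the other side.

*Step 1: choice of $D$ and $D'$.* Call $X\in\mathfrak X$ *regular* if the characteristic polynomials of its $d$ blocks are pairwise coprime. The regular elements form an open set of full measure, and their centralizers lie in $M$.

The elements of the compact set $M\cap U^1\varpi^\lambda U^1$ that commute with $\beta_0$ form $T^1\varpi^\lambda$, by 2.1.1. So for regular $X$ close enough to $\beta_0$,
$$Z_G(X)\cap U^1\varpi^\lambda U^1\subset O_\lambda\qquad(\lambda\in\Sigma).\tag{4.2}$$
Fix a non-empty compact open set $D$ of such $X$, which also satisfy $gXg^{-1}\in\beta_0U^1$.

On the other side, $M'$ is the diagonal torus, so the analogue of (4.2) holds for every regular $X'$. Fix a compact open set $D'$ of regular elements with $\operatorname{vol}(D)+\operatorname{vol}(D')>1$.

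*Step 2: choice of $n$.* If $\gamma$ intertwines $\psi_X$, then
$$\gamma X\gamma^{-1}-X\in\mathfrak l+\gamma\mathfrak l\gamma^{-1},\qquad \mathfrak l=\varpi_F^{n}\,\mathfrak a_{1-d(\lfloor a/2\rfloor+1)}.$$
The lattice $\mathfrak l$ shrinks to zero as $n\to\infty$. By (4.2) and the compactness of $D\times(U^1\varpi^\lambda U^1\smallsetminus O_\lambda)$, the following holds for large $n$:
$$\text{if } X\in D,\ \lambda\in\Sigma \text{ and }\gamma\in U^1\varpi^\lambda U^1\text{ intertwines }\psi_X,\text{ then }\gamma\in O_\lambda.\tag{4.3}$$
The same is true for $D'$. Fix such an $n$, for which $\varphi$ exists and $g^{-1}U^sg\subset U^\flat$.

By Lemma 4.2.5, there is $\chi$ such that $\tau_\chi$ contains $\psi_X$ with $X\in D$, and $\tau_{\chi'}$ contains $\psi_{X'}$ with $X'\in D'$. Let $f\in H_1$ be the minimal projection onto a $\psi_X$-eigenline in $\tau_\chi$. Choose $f'\in M_l(H'_1)$ similarly. After conjugating $\varphi$ by a unit of $M_l(H_1')$, we may assume that $\varphi(f)=f'$. This preserves (a) and (b).

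By (4.3), the elements of $fH_{\varpi^\lambda}f$ are supported on $O_\lambda$ for $\lambda\in\Sigma$, and their images are supported on $O'_\lambda$. In particular, $f'$ is supported on $O'_0$.

*Step 3: the elements to be transported.* By Lemma 4.2.3, we can choose $0\neq y_\lambda\in fH_{\varpi^\lambda}f$ for each $\lambda\in\Sigma$. The element $y_\lambda y_\lambda^*$ is non-zero and supported on $O_\lambda O_\lambda^{-1}\subset U^1$. It therefore lies in $fH_1f=\mathbb Cf$. Thus $y_\lambda$ has a right inverse in $fHf$, and right multiplication by $y'_\lambda=\varphi(y_\lambda)$ is injective on $M_l(H')f'$.

Since $gXg^{-1}\in\beta_0U^1$, we have $\psi_X(g^{-1}ug)=\psi_\beta(u)$ for $u\in U^s$. So $h=gf$ satisfies $eh=h$, and it is a non-zero element of $Hf$. By (4.1), $h$ is supported on the Cartan type $c(g)$, and $hy_\lambda=gy_\lambda$ is supported on the type $c(g\varpi^\lambda)$. By (b), the same holds for $h'=\varphi(h)$ and $h'y'_\lambda$.

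*Step 4: conclusion.* Fix $\lambda\in\Sigma$. Write $h'=\sum_ch'_c$, where $h'_c$ is the restriction of $h'$ to the set of $\gamma$ with $c(\gamma\varpi'^\lambda)=c$. By (4.1), this condition on elements of type $c(g)$ is invariant under right multiplication by $O'_0$. Hence $h'_cf'=h'_c$.

Again by (4.1), $h'_cy'_\lambda$ is supported on the type $c$. It is non-zero whenever $h'_c$ is. So $h'_c=0$ unless $c=c(g\varpi^\lambda)$. As this holds for each $\lambda\in\Sigma$, any $g'$ in the support of $h'$ has the required property. ∎

### 4.4. Some projective geometry

Put $A=\mathfrak o_E/\mathfrak p_E^m$ and $A'=\mathfrak o_{E'}/\mathfrak p_{E'}^m$. Consider the following $Q^{2m}+3$ vectors in $A^3$:
$$P(x,y)=(1,x,y)\quad(x,y\in A),\qquad B_1=(0,1,0),\quad B_2=(0,0,1),\quad B_3=(0,1,1).$$

**Lemma 4.4.1.** *Suppose that to each of these vectors is assigned a vector in $A'^3$, in such a way that corresponding $3\times3$ determinants vanish together and are units together. Then $A\simeq A'$.*

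*Proof.* We may change the basis of $A'^3$ and rescale the assigned vectors by units. In this way we arrange that $P(0,0)$, $B_1$, $B_2$ and $P(1,1)$ keep their coordinates, and that each $P(x,y)$ keeps its first coordinate.

The vanishing determinants of $(P(x,y),P(x,y_1),B_2)$ and $(P(x,y),P(x_1,y),B_1)$ show that $P(x,y)$ goes to $(1,\alpha(x),\alpha_1(y))$ for two maps $\alpha,\alpha_1:A\to A'$ preserving $0$ and $1$. The triple $(P(0,0),P(1,1),P(x,x))$ gives $\alpha=\alpha_1$. The triples $(B_1,B_2,B_3)$, $(P(0,0),P(1,1),B_3)$ and $(P(0,0),B_2,B_3)$ show that $B_3$ goes to a unit multiple of $(0,1,1)$.

Now $(P(0,y),P(x,x+y),B_3)$ gives $\alpha(x+y)=\alpha(x)+\alpha(y)$, and $(P(0,0),P(1,y),P(x,xy))$ gives $\alpha(xy)=\alpha(x)\alpha(y)$. The triple $(P(0,0),P(x,0),B_2)$ has determinant $x$, so $\alpha$ is injective. Finally, $A$ and $A'$ have the same cardinality. ∎

*Proof of Theorem 4.1.2.* Take
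$$g=\begin{pmatrix}1_3&*\\0&\varpi^m1_{d-3}\end{pmatrix}\in M_d(\mathfrak o_E),$$
such that all the vectors of Lemma 4.4.1 occur, modulo $\varpi^m$, among the columns of its first three rows. For $C\subset\{1,\dots,d\}$, let $\lambda_C$ be $0$ on $C$ and $dm$ elsewhere. Apply Proposition 4.3.1 to the set of all $\lambda_C$. The resulting $g'$ has the same Cartan type as $g$, so it is integral.

For $\gamma=g$ or $g'$, let $v_C(\gamma)$ be the least valuation of a minor of size $|C|$ taken from the columns in $C$. Laplace expansion gives $0\le v_C(\gamma)\le v(\det\gamma)<dm$. Therefore $v_C(g)$ is the least valuation of any minor of size $|C|$ of $g\varpi^{\lambda_C}$, which is the sum of the $|C|$ smallest entries of its Cartan type. The same applies to $g'$. So $v_C(g')=v_C(g)$ for all $C$.

Since $v_{\{1,2,3\}}(g')=0$, we may multiply $g'$ on the left by an element of $GL_d(\mathfrak o_{E'})$ so that its first three columns are standard basis vectors. Since $v_{\{1,2,3,j\}}(g')\geq m$ for $j>3$, all its other rows then vanish modulo $\varpi'^m$. The equalities for $|C|=3$ now say that its first three rows satisfy the hypothesis of Lemma 4.4.1. ∎

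### 4.5. Proof of the second main theorem

**4.5.1.** Let $F$ have characteristic zero. As $[E:F]$ is fixed, it suffices to treat one residue field $k_E$ and one ramification index $b$ divisible by $p$. Let $F_1/F$ be unramified with residue field $k_E$. For $\zeta\in k_E^\times$, define two totally ramified extensions of $F_1$ by Eisenstein equations:
$$E_0(\zeta):\ x^b=\zeta\varpi_F,\qquad\qquad E_1(\zeta):\ x^b=\zeta\varpi_F(1+x).$$
The exponents of their differents over $F_1$ are $b\,v_F(b)+b-1$ and $b$, respectively. These are distinct, so the two rings of integers are not isomorphic.

An inverse limit of non-empty finite sets is non-empty, so the two rings already have non-isomorphic truncations of some length $m$. Choose one $m$ that works for all $\zeta$, and let $d\geq Q^{2m}+3$.

**4.5.2.** Suppose that Howe–Moy isomorphisms exist for types with these invariants and arbitrarily large $a$. There are finitely many extensions of $F$ of a given degree. So, passing to a subsequence, we may assume that $E$ is fixed and that
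$$\beta\in\varpi_F^{-n}\kappa\varpi^{-a_0}(1+\mathfrak p_E),$$
with $\kappa\in k_E^\times$ and $a_0\geq1$ fixed and $n\to\infty$. Write $\varpi^b\equiv\zeta\varpi_F$ modulo $1+\mathfrak p_E$.

For $\nu=0,1$, identify $E_\nu(\zeta)$ with $E$ as an $F_1$-vector space by $x^j\mapsto\varpi^j$, $0\le j<b$. This respects the valuation filtrations, and $x$ and $\varpi$ induce the same operator on the associated graded space.

The minimal element $\varpi_F^{-n}\kappa x^{-a_0}$ of $E_\nu(\zeta)$ therefore defines the same groups $U^j$, the same character of $U^s$ and the same algebra $H$ as $\beta$ does. Moreover $x^\lambda\in\varpi^\lambda U^1$, and the Cartan types defined by the two fields agree, by their description in 4.1.1.

The given isomorphisms $H\simeq M_l(H^E)$ thus satisfy the hypotheses of Theorem 4.1.2, with source field $E_\nu(\zeta)$ and target field $E$. So the rings of integers of $E_0(\zeta)$ and $E_1(\zeta)$ both have truncation of length $m$ isomorphic to $\mathfrak o_E/\mathfrak p_E^m$. This contradicts the choice of $m$ and proves Theorem 1.3.2. ∎
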